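\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{propo}[lem]{Proposition}
\newtheorem{innerthm}{Theorem}
\newenvironment{thm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Tightness implies the central limit theorem]{Under a logarithmic strong mixing rate, tightness implies the central limit theorem and, up to a coboundary, the invariance principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
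Giraudo and Voln\'y showed that a $\beta$-mixing sequence can satisfy the central limit theorem without the weak invariance principle. Their example is an i.i.d.\ sequence plus a coboundary. We prove that, for sums of size $\sqrt n$ and a logarithmic mixing rate, coboundaries are the only obstruction to either theorem.

Let a strictly stationary sequence satisfy $\alpha(n)=O((\log n)^{-\gamma})$ with $\gamma>1$. No moment is assumed. Then either the sequence is a constant plus a coboundary, or it satisfies a nondegenerate central limit theorem with normalization $\sqrt n$, or the concentration function of $S_n/\sqrt n$ tends to zero. In the second case the weak and the almost sure invariance principles hold after a coboundary is subtracted. The trichotomy fails for $\gamma=1$. For $\beta$-mixing sequences, the central limit theorem implies the weak invariance principle up to a coboundary without any rate.
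\end{abstract}
\maketitle

\section{Introduction and notations}

Throughout, $T$ is an invertible measure preserving transformation of a probability space $(\Omega,\F,\mu)$ and $f$ is a real measurable function on $\Omega$. We study the strictly stationary sequence $X_k:=f\circ T^k$ and its sums $S_n=S_n(f):=X_0+\dots+X_{n-1}$. No integrability is assumed unless it is stated.

A \emph{coboundary} is a function $g-g\circ T$ with $g$ measurable. Its partial sums $g-g\circ T^n$ form a tight sequence, so it has no effect on the limit law of $S_n/a_n$ when $a_n\to\infty$. The \emph{weak invariance principle} with normalization $a_n$ is the convergence in law of $(S_{\lfloor nt\rfloor}/a_n)_{0\le t\le1}$ to a Brownian motion in the Skorohod space $D[0,1]$.

Let $\F_u^v$ be the $\sigma$-algebra generated by the $X_k$ with $u\le k\le v$. The mixing coefficients we need are
\begin{align*}
\alpha(n)&:=\sup\{|\mu(A\cap B)-\mu(A)\mu(B)|:\ A\in\F_{-\infty}^0,\ B\in\F_n^\infty\},\\
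\beta(n)&:=\E\sup\{|\mu(B\mid\F_{-\infty}^0)-\mu(B)|:\ B\in\F_n^\infty\},\\
\rho(n)&:=\sup\{|\operatorname{Corr}(U,V)|:\ U\in\mathbb L^2(\F_{-\infty}^0),\ V\in\mathbb L^2(\F_n^\infty)\}.
\end{align*}
The sequence is \emph{strongly mixing} if $\alpha(n)\to0$ and \emph{$\beta$-mixing} if $\beta(n)\to0$. Of the three coefficients, $\alpha(n)$ is the smallest; see \cite{BradleyBook}. We write $u\lesssim v$ or $u=O(v)$ for a bound up to a constant factor, and $u\asymp v$ for a two-sided bound.

Giraudo and Voln\'y \cite{GV} obtained a $\beta$-mixing sequence with the central limit theorem but without the weak invariance principle by adding a coboundary to an i.i.d.\ sequence. Herrndorf's orthonormal counterexample to the central limit theorem \cite{HerrCLT}, which mixes arbitrarily fast, has tight partial sums and is therefore a coboundary too. One may ask whether a mixing sequence whose sums have size $\sqrt n$ can violate these limit theorems for any other reason. We show that it cannot, as soon as
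\begin{equation}\label{rate}
\alpha(n)=O\big((\log n)^{-\gamma}\big)\quad\text{for some }\gamma>1 .
\end{equation}

\begin{thm}{A}\label{A}
Assume \eqref{rate}. Then exactly one of the following holds:
\begin{enumerate}[label=\alph*)]
\item\label{cob} $f-a$ is a coboundary for some $a\in\R$;
\item\label{clt} $(S_n-na)/\sqrt n$ converges in law to $N(0,\sigma^2)$ for some $a\in\R$ and $\sigma>0$;
\item\label{diss} $\sup_{x\in\R}\mu\{|S_n-x|\le\sqrt n\}\to0$.
\end{enumerate}
In case \ref{diss}, $\limsup_n|S_n-b_n|/\sqrt{n\log\log n}=\infty$ a.s.\ for every real sequence $(b_n)$.
\end{thm}

For i.i.d.\ sequences, the three cases correspond to zero, positive finite, and infinite variance. In case \ref{clt} the next theorem applies to $f-a$.

\begin{thm}{A'}\label{Ap}
Assume \eqref{rate} and suppose that $(S_n/\sqrt n)_{n\ge1}$ is tight. Then there are $\sigma\ge0$, a decomposition $f=\tilde f+g-g\circ T$, a nondecreasing sequence $(t_n)$ with $t_n/n\to\sigma^2$ and, on an extension of the probability space, a standard Brownian motion $B$ such that
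\[
S_n(\tilde f)-B(t_n)=o(\sqrt n)\quad\text{a.s.}
\]
In particular $S_n(f)/\sqrt n$ converges in law to $N(0,\sigma^2)$. If $\sigma>0$, then $\tilde f$ satisfies the weak invariance principle and Strassen's law of the iterated logarithm.
\end{thm}

The exponent in \eqref{rate} cannot be lowered to $1$.

\begin{thm}{B}\label{B}
There is a centered strictly stationary sequence with moments of all orders, $\Var S_n\asymp n$ and $\alpha(n)=O(1/\log n)$, such that $S_n/\sqrt n$ converges along a subsequence to a nondegenerate law which is not normal. It satisfies none of \ref{cob}, \ref{clt}, \ref{diss}.
\end{thm}

Under $\beta$-mixing, the passage from a limit law to the functional theorem needs no rate, and any normalization is allowed.

\begin{thm}{C}\label{C}
Let $(X_k)$ be $\beta$-mixing, let $a_n\to\infty$, and suppose that $S_n/a_n$ converges to a nondegenerate law $\nu$. Then $f=\tilde f+g-g\circ T$, where $(S_{\lfloor nt\rfloor}(\tilde f)/a_n)_{0\le t\le1}$ converges in the Skorohod $J_1$ topology to the stable L\'evy process whose law at time $1$ is $\nu$.
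\end{thm}

\begin{rem}
Assume \eqref{rate}, and let $f\in\mathbb L^2$ be centered and not a coboundary. If $\liminf_n\Var(S_n)/n<\infty$, Chebyshev's inequality excludes \ref{diss} and forces $a=0$. Hence $S_n/\sqrt n$ converges to $N(0,\sigma^2)$ with $0<\sigma^2\le\liminf_n\Var(S_n)/n$. Applying Theorem~\ref{Ap} to linear functionals shows also that, under \eqref{rate}, tightness of $S_n/\sqrt n$ implies the central limit theorem in any separable Banach space.
\end{rem}

\begin{rem}
The central limit theorems of Ibragimov \cite{Ib62}, of Doukhan, Massart and Rio \cite{DMR} and of Merlev\`ede and Peligrad \cite{MP} require at least $\alpha(n)=o(1/n)$. So does Gordin's theorem for strongly mixing sequences with $\E|S_n|=O(\sqrt n)$; see \cite{BradleyGordin}. By Theorem~\ref{A}, polynomial rates are needed only to control the size of the sums. Logarithmic rates were known to suffice for the stronger coefficient $\rho$ \cite{Ib75}.

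Criteria without rates assume more about the sums. Denker \cite{Denker} uses uniform integrability of $S_n^2/\Var S_n$. Dehling, Denker and Philipp \cite{DDP} suppose that $\Var S_n$ is regularly varying of index $1$. Under a nondegeneracy condition they obtain a normal limit along a subsequence, and along the whole sequence if $\E|S_n|$ is also regularly varying of index $1/2$.

The results closest to ours concern Markov chains. Chen \cite[Theorem~II.3.1]{Chen} deduced the central limit theorem from tightness of $S_n/\sqrt n$ for Harris chains; see also Peligrad \cite{Pel}. Property \ref{diss} is the ``complete dissipation'' which Bradley verifies for the counterexamples in \cite{BradleyRev}.
\end{rem}

\begin{rem}
The process of \cite[Theorem~A]{GV} is $\beta$-mixing at a polynomial rate, so $g$ cannot be omitted from Theorem~\ref{Ap} or Theorem~\ref{C}. Conversely, by Theorem~\ref{C}, every $\beta$-mixing counterexample is a coboundary perturbation of a process which satisfies the weak invariance principle. When the limit is normal, $f$ itself satisfies that principle if and only if $\max_{k\le n}|g\circ T^k|/a_n\to0$ in probability. Indeed, the difference of the two partial sum processes has vanishing finite dimensional limits, so it is asymptotically equicontinuous exactly when it tends to $0$ uniformly. This can be compared with Herrndorf's criterion for $\phi$-mixing sequences \cite{HerrWIP}.
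\end{rem}

\begin{rem}
Theorems~\ref{A} and~\ref{B} identify the critical power of the logarithm. We do not know whether \eqref{rate} can be weakened to $\sum_n\alpha(n)/n<\infty$.
\end{rem}

\medskip
\centerline{\textbf{About the method of proof}}
\smallskip

Passing from $S_{2^j}$ to $S_{2^{j+1}}$ is nearly a convolution. We find a variance, truncated at a slowly growing level, which this operation can only increase, up to errors summable in $j$. Its increments dominate the tails of the sums. If it stays bounded, the tails are summable over $j$, and a Gaussian approximation follows.

Without moments, the gaps between blocks cannot be discarded at a summable cost, because a coboundary may have arbitrarily heavy tails. We therefore replace the path $(S_k)$ by its moving median. Lemma~\ref{median} shows that nearby medians differ significantly only with a probability comparable to a mixing coefficient. The function $g$ of Theorem~\ref{Ap} is a median as well, taken at a random scale.

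\section{Proof}

\subsection{Preliminaries}

Let $U$ and $V$ be complex variables bounded by $1$, measurable for $\F_{-\infty}^k$ and $\F_{k+n}^\infty$ respectively. We use freely the bounds
\[
|\E UV-\E U\,\E V|\le16\alpha(n),\qquad \E|\E(V\mid\F_{-\infty}^k)-\E V|\le16\alpha(n).
\]
When independent processes are joined, $\alpha$ is subadditive and $\rho$ is the supremum of the individual coefficients \cite[Chapter~6]{BradleyBook}. For a real variable $Y$ and $\tau>0$ we have the truncation inequalities
\begin{equation}\label{trunc}
\mu\{|Y|>2/\tau\}\le2\sup_{|t|\le\tau}|1-\E e^{\ii tY}|,\qquad
\E\min(\tau^2Y^2,1)\lesssim\sup_{|t|\le\tau}|1-\E e^{\ii tY}| .
\end{equation}

Put $\varphi_n(t):=\E e^{\ii tS_n}$. For any strongly mixing sequence,
\begin{equation}\label{kappa}
\kappa(t):=\sup_{k,l\ge0}|\varphi_{k+l}(t)-\varphi_k(t)\varphi_l(t)|\to0\quad\text{as }t\to0 .
\end{equation}
Indeed, appending $m$ terms to $S_{k+l}$ and deleting the $m$ terms which follow $S_k$ gives $\kappa(t)\le16\alpha(m)+2\E|e^{\ii tS_m}-1|$ for every $m$.

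In \eqref{rate} we may assume $\gamma\le2$. Set $\eta:=(\gamma-1)/2$, fix an integer $d>1/\eta$, and let
\[
p:=2d+2,\qquad K_j:=\lceil j^\eta\rceil,\qquad n_j:=K_j2^j .
\]
Then $2\le n_{j+1}/n_j\to2$, and
\begin{equation}\label{summable}
\sum_j\big(K_j^{-d}+K_jj^{-\gamma}\big)<\infty,\qquad K_j^2j^{-\gamma}\to0 .
\end{equation}
Define
\[
\Phi(s):=\int_0^se^{-v^d}dv,\qquad F(x):=\Phi(x^2),\qquad G(x):=\min(|x|,1)^p .
\]
We have $F(x)\asymp\min(x^2,1)$ and $|F(x)-x^2|\le|x|^p$, and $\Phi(\infty)-F$ is a Schwartz function. Since $\Phi$ is concave and $\Phi(0)=0$, the quantity $K\Phi(s/K)$ is nondecreasing in $K$.

\begin{lem}\label{elem}
There are $c_*,C_*>0$ such that for all real $x,y$,
\[
F\Big(\frac{x+y}{\sqrt2}\Big)+F\Big(\frac{x-y}{\sqrt2}\Big)-F(x)-F(y)\ge c_*\max(G(x),G(y))-C_*\min(G(x),G(y)).
\]
\end{lem}

\begin{proof}
We may assume $0\le y\le x$. Call the left side $D$, and put $u:=\min(x,1)$ and $s:=x^2+y^2$. If $y\le u/4$, write
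\[
D=\int_{y^2}^{(x-y)^2/2}\big(\Phi'(v)-\Phi'(s-v)\big)\,dv .
\]
The integrand is nonnegative because $v\le s/2$. The range contains $[u^2/16,u^2/4]$, where the integrand is at least $\Phi'(u^2/4)-\Phi'(3u^2/4)\gtrsim u^{2d}$. Hence $D\ge c_*G(x)$.

If $y>u/4$, then $G(x)\le4^pG(y)$. Also $|D|\lesssim G(x)$, because $F$ is bounded and $|F(z)-z^2|\le|z|^p$. It suffices to take $C_*$ large.
\end{proof}

Fix $\delta\in(0,1/100]$ with $16\delta C_*\le c_*/2$. We measure the inverse size of the sums by the nonincreasing sequence
\[
\tau(n):=\sup\{\tau>0:\ |\varphi_k(t)-1|\le\delta\text{ for all }k\le n,\ |t|\le\tau\}\in(0,\infty].
\]

\subsection{Medians of the partial sums}

Intervals of indices are intervals of nonnegative integers. The median of a finite list means its smallest median. Let $m(I)$ be the median of $(S_k)_{k\in I}$. Then $m(I+k)=S_k+m(I)\circ T^k$, and $m(I)-m(I')$ depends only on the $X_k$ with $k$ in the smallest interval containing $I\cup I'$. By Markov's inequality,
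\begin{equation}\label{medtail}
\mu\{|m(I)|>x\}\le2\max_{k\in I}\mu\{|S_k|>x\}.
\end{equation}

\begin{lem}\label{median}
Let $\ell\ge2$ be an integer and let $\tau\le\tau(\ell^7)$ be a positive real number. Let $I,I'$ be intervals of at least $\ell^4$ points, contained in a common interval of $\ell^6$ points. Then
\[
\mu\{|m(I)-m(I')|>2/\tau\}\lesssim\eps:=\alpha(\ell)+\ell^{-1/2},
\]
with a constant depending only on $\delta$.
\end{lem}

\begin{proof}
We may assume $I,I'\subset[0,\ell^6)$. In the first two steps we fix $t\in[-\tau,\tau]$ and write $\varphi_k=\varphi_k(t)$ and $\psi=\overline{\varphi_\ell}$.

\emph{Step 1: an averaged product formula.} Let $\xi_k:=e^{-\ii t(S_{k+\ell}-S_k)}-\psi$, a centered variable, and let $\xi'_k:=\E(\xi_k\mid\F_{-\infty}^{k-\ell})$. Then $\E|\xi_k'|\lesssim\alpha(\ell)$, and the bounded variables $\xi_k-\xi'_k$ are orthogonal at distance $2\ell$ or more. So for every interval $H$,
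\begin{equation}\label{lln}
\E\Big|\frac1{|H|}\sum_{k\in H}\xi_k\Big|\lesssim\alpha(\ell)+\sqrt{\ell/|H|}.
\end{equation}
The factor $\psi+\xi_k$ deletes a gap of length $\ell$. Hence for $k,l\ge0$,
\begin{equation}\label{delete}
\psi\,\varphi_{k+l+\ell}+\E\big(e^{\ii tS_{k+l+\ell}}\xi_k\big)=\varphi_k\varphi_l+O(\alpha(\ell)).
\end{equation}

Let $s\ge\ell^2$. Let $A,A'$ be i.i.d.\ random indices, independent of the process, whose law is a mixture of uniform laws on intervals of $s$ points. Given the two intervals and the value of $A+A'$, the index $A$ is uniform on an interval $H$, and $\E(1/|H|)=(2s-1)/s^2\le2/s$. Moreover, the laws of $A+A'$ and $A+A'+\ell$ are within $\ell/s$ in total variation. We average \eqref{delete} over $(k,l)=(A,A')$ and use \eqref{lln} to get
\begin{equation}\label{product}
\psi\,\E\varphi_{A+A'}=(\E\varphi_A)^2+O(\eps).
\end{equation}

\emph{Step 2: the averages of $\varphi_k$ are nearly constant.} Let $A_0$ be uniform on an interval of $s\ge\ell^2$ points in $[0,\ell^6]$. Let $A_i$ be the sum of $2^i$ independent copies of $A_0$, and put $z_i:=\E\varphi_{A_i}/\psi$. Formula \eqref{product} applies to each $A_i$ and gives $z_{i+1}=z_i^2+O(\eps)$. If $2^i\le\ell$, then $A_i\le\ell^7$, so $|z_i-1|\le2\delta/(1-\delta)\le1/2$. For these $i$ we have $|z_i+1|\ge3/2$, whence
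\[
|z_i-1|\le\tfrac23|z_{i+1}-1|+O(\eps).
\]
Iteration gives $|z_0-1|\lesssim\eps+(2/3)^{\log_2\ell}\lesssim\eps$. Thus, for every interval $H\subset[0,\ell^6]$,
\begin{equation}\label{flat}
\Big|\sum_{k\in H}(\varphi_k-\psi)\Big|\lesssim\eps|H|+\ell^2 .
\end{equation}

Put $h_J(t):=|J|^{-1}\sum_{k\in J}e^{\ii tS_k}$. Let $J,J'\subset[0,\ell^6)$ be intervals of at least $\ell^4$ points. The real part of $\E h_J\overline{h_{J'}}$ is the average of $\operatorname{Re}\varphi_{|k-k'|}$ over $J\times J'$. For fixed $k$, the number $|k-k'|$ runs through at most two intervals. By \eqref{flat}, the average equals $\operatorname{Re}\psi+O(\eps)$. This includes the case $J=J'$, so
\begin{equation}\label{ecf}
\E|h_J(t)-h_{J'}(t)|^2\lesssim\eps .
\end{equation}

\emph{Step 3: from characteristic functions to medians.} We regard $h_J$ as an element of the unit ball of $\mathbb L^2([-\tau,\tau],dt/2\tau)$. Let $J_i:=[2i\ell^4,(2i+1)\ell^4)$ for $0\le i<\ell$. The norm $\|h_{J_i}\|$ depends only on $(X_k)_{k\in J_i}$, and $\E\|h_{J_i}\|\ge\E\|h_{J_i}\|^2\ge1-\delta$. The average of these $\ell$ norms has variance $O(\ell^{-1}+\alpha(\ell))$. By Chebyshev's inequality and \eqref{ecf}, outside an event of probability $O(\eps)$,
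\[
\frac1\ell\sum_i\|h_{J_i}\|\ge1-2\delta,\qquad\frac1\ell\sum_i\|h_I-h_{J_i}\|\le\delta,\qquad\|h_I-h_{I'}\|\le\delta .
\]
In that case $\|h_I\|\ge1-3\delta$, and
\[
\frac1{|I||I'|}\sum_{k\in I,\,k'\in I'}\frac{\sin\tau(S_k-S_{k'})}{\tau(S_k-S_{k'})}=\langle h_I,h_{I'}\rangle\ge(1-3\delta)^2-\delta>\frac78 .
\]
If $|m(I)-m(I')|>2/\tau$, at least a quarter of the pairs satisfy $\tau|S_k-S_{k'}|>2$, and their terms are at most $1/2$. The average would then be at most $7/8$.
\end{proof}

\subsection{Monotonicity of a truncated variance}

Assume \eqref{rate}. Let $\ell_j:=\lfloor2^{j/14}\rfloor$ and $q_j:=\ell_j^5$. We consider only $j$ so large that $\ell_j\ge10$, $q_{j+1}\le2q_j$ and $12q_j\le2^j$. Define
\[
Z^j_k:=m\big([k,k+q_j)\big),\qquad U_j:=Z^j_{2^j-2q_j}-Z^j_0,\qquad\chi_j(t):=\E e^{\ii tU_j}.
\]
The variable $U_j$ depends only on the $X_k$ with $0\le k<2^j-q_j$. So the variables $U_j\circ T^{i2^j}$ are separated by gaps of length $q_j$, and $\alpha(q_j)\lesssim j^{-\gamma}$.

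For $\lambda>0$, call $(j,\lambda)$ \emph{admissible} if
\[
\lambda2^{j/2}\tau(2^j)\ge1\qquad\text{and}\qquad\lambda2^{j/2}\tau(\ell_j^7)\ge j^2 .
\]
In this subsection $(j,\lambda)$ is admissible, and constants depend only on those in \eqref{rate}. The first condition, with \eqref{trunc} and \eqref{medtail}, gives
\begin{equation}\label{Utail}
\mu\{|U_j|>4\lambda2^{j/2}\}\le8\delta .
\end{equation}

A \emph{gap term} at level $j$ is a difference $m(I)-m(I')$, where $I$ and $I'$ have at least $q_j$ points and lie in a common interval of $10q_j$ points. By the second condition and Lemma~\ref{median}, each gap term $\Gamma$ satisfies
\begin{equation}\label{gap}
\mu\{|\Gamma|>2\lambda2^{j/2}j^{-2}\}\lesssim j^{-\gamma}.
\end{equation}
The variable $U_{j+1}-U_j-U_j\circ T^{2^j}$ is a sum of three gap terms, located near $0$, $2^j$ and $2^{j+1}$. Hence
\begin{equation}\label{double}
|\chi_{j+1}(t)-\chi_j(t)^2|\lesssim(1+|t|\lambda2^{j/2})\,j^{-\gamma},\qquad t\in\R .
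\end{equation}
For $r\ge1$ we also have
\begin{equation}\label{blocks}
S_{r2^j}+Z_0^j\circ T^{r2^j}-Z_0^j=Z^j_{r2^j}-Z_0^j=\sum_{0\le i<r}(U_j+\Gamma_j)\circ T^{i2^j},
\end{equation}
where $\Gamma_j:=Z^j_{2^j}-Z^j_{2^j-2q_j}$ is a gap term. Therefore
\begin{equation}\label{power}
|\varphi_{r2^j}(t)-\chi_j(t)^r|\lesssim rj^{-\gamma}+\E|e^{\ii tZ_0^j}-1|\qquad\text{if }|t|\lambda2^{j/2}\le1 .
\end{equation}

Let $\tilde U_j$ be the difference of two independent copies of $U_j$, and put
\[
V_j(\lambda):=K_j\,\E F\Big(\frac{\tilde U_j}{\lambda\sqrt{n_j}}\Big),\qquad
L_j(\lambda):=K_j\,\E G\Big(\frac{\tilde U_j}{\lambda\sqrt{n_j}}\Big).
\]
Thus $V_j(\lambda)$ is a smooth version of the variance of $\tilde U_j/(\lambda2^{j/2})$ truncated at $\sqrt{K_j}$. By \eqref{trunc} and the inequality $1-x^2\le-2\log x$,
\begin{equation}\label{Vupper}
V_j(\lambda)\lesssim\sup\big\{-\log|\chi_j(t)|^{K_j}:\ |t|\lambda\sqrt{n_j}\le1\big\}.
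\end{equation}

\begin{propo}\label{mono}
There is a summable sequence $e_j\ge0$ such that for all admissible $(j,\lambda)$,
\[
V_{j+1}(\lambda)\ge V_j(\lambda)+\tfrac14c_*L_j(\lambda)-e_j .
\]
\end{propo}

\begin{proof}
Let $Y,Y'$ be independent copies of $\tilde U_j/(\lambda\sqrt{n_j})$, and let $W:=\tilde U_{j+1}/(\lambda\sqrt{2n_j})$. Since $K_{j+1}\ge K_j$, we have $V_{j+1}(\lambda)\ge K_j\E F(W)$. By \eqref{double}, the characteristic functions of $W$ and $(Y+Y')/\sqrt2$ differ at $u$ by $O((1+|u|)j^{-\gamma})$. Fourier inversion for $\Phi(\infty)-F$ gives
\[
\E F(W)=\E F\big((Y+Y')/\sqrt2\big)+O(j^{-\gamma}).
\]
By \eqref{Utail}, $\mu\{|Y'|>8K_j^{-1/2}\}\le16\delta$. Hence
\[
\E\min(G(Y),G(Y'))\le8^pK_j^{-d-1}+16\delta\,\E G(Y).
\]
As $Y'$ is symmetric, Lemma~\ref{elem} and the choice of $\delta$ yield
\[
2\E F\big((Y+Y')/\sqrt2\big)-2\E F(Y)\ge\tfrac12c_*\E G(Y)-8^pC_*K_j^{-d-1}.
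\]
Multiply by $K_j/2$ and use \eqref{summable}.
\end{proof}

\subsection{Gaussian approximation along a grid}

We begin the proof of Theorem~\ref{Ap}. Tightness gives $\tau(n)\gtrsim n^{-1/2}$. After multiplying $f$ by a constant, we may assume $\tau(n)\ge n^{-1/2}$. Then $(j,1)$ is admissible for large $j$. We take $\lambda=1$ and $j\ge j_1$, where $j_1$ is large enough for the estimates below. By \eqref{medtail},
\begin{equation}\label{Ztight}
\text{the family }\big(Z^j_k/\sqrt{k+q_j}\big)_{j,k}\text{ is tight.}
\end{equation}

Take $r=K_j$ in \eqref{power}. It shows that $|\chi_j(t)|^{K_j}\ge1/2$ for $|t|\le n_j^{-1/2}$ and large $j$. By \eqref{Vupper}, the sequence $V_j(1)$ is bounded. Proposition~\ref{mono} now implies that it has a limit, which we call $2\sigma^2$, and that $\sum_jL_j(1)<\infty$.

Put $\Lambda_j:=K_j\E G(U_j/\sqrt{n_j})$. From $G(x)\le2^p(G(x-y)+G(y))$ and \eqref{Utail} we get $\Lambda_j\lesssim L_j(1)+K_j^{-d}$. So
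\begin{equation}\label{Lambda}
\sum_j\Lambda_j<\infty .
\end{equation}

\begin{lem}\label{meanvar}
Let $\bar U_j:=U_j\mathbf 1_{\{|U_j|\le\sqrt{n_j}\}}$, $u_j:=\E\bar U_j$ and $v_j:=2^{-j}\Var\bar U_j$. Then $v_j\to\sigma^2$ and $K_ju_j=o(\sqrt{n_j})$.
\end{lem}

\begin{proof}
With $\bar x:=x\mathbf 1_{\{|x|\le1\}}$ we have $|F(x-y)-(\bar x-\bar y)^2|\lesssim G(x)+G(y)$. Hence $|V_j(1)-2v_j|\lesssim\Lambda_j\to0$.

Fix an integer $R$ and take $r=RK_j$ in \eqref{blocks}. By \eqref{gap}, \eqref{Ztight} and the bound $K_j\mu\{U_j\ne\bar U_j\}\le\Lambda_j$, the difference
\[
\frac{S_{Rn_j}}{\sqrt{Rn_j}}-\sqrt R\,\frac{K_ju_j}{\sqrt{n_j}}-\frac1{\sqrt{Rn_j}}\sum_{i<r}(\bar U_j-u_j)\circ T^{i2^j}
\]
tends to $0$ in probability. The last term is centered, with variance $v_j+O(RK_j^2j^{-\gamma})\to\sigma^2$. By tightness of $(S_n/\sqrt n)$, the number $\sqrt R\limsup_jK_j|u_j|/\sqrt{n_j}$ is bounded independently of $R$. Let $R\to\infty$.
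\end{proof}

Let $\mathcal G_j$ be the set of multiples of $2^j$ in $[n_j,n_{j+1})$. It has $O(K_j)$ points, and the intervals $[k,k+2^j)$, $k\in\mathcal G_j$, tile $[n_j,n_{j+1})$. Define $t_n:=0$ for $n\le n_{j_1}$, and $t_{n+1}:=t_n+v_j$ for $n_j\le n<n_{j+1}$. Then $t_n/n\to\sigma^2$.

\begin{propo}\label{grid}
On an extension of the space there is a standard Brownian motion $B$ such that $\max_{k\in\mathcal G_j}|Z^j_k-B(t_k)|=o(\sqrt{n_j})$ a.s.
\end{propo}

\begin{proof}
For $k\in\mathcal G_j$ let $\xi_k:=\bar U_j\circ T^k-u_j$. We make three approximations. In each of them, the error accumulated along $\mathcal G_j$ is a.s.\ $o(\sqrt{n_j})$. This suffices, because $\sum_{i\le j}\sqrt{n_i}\lesssim\sqrt{n_j}$.

First replace the increments $Z^j_{k+2^j}-Z^j_k$ by $\xi_k$, and neglect the gap term $Z^{j+1}_{n_{j+1}}-Z^j_{n_{j+1}}$. By \eqref{gap}, \eqref{summable}, \eqref{Lambda} and the Borel--Cantelli lemma, a.s.\ for large $j$ no truncation occurs and the gap terms involved are at most $2^{j/2+1}j^{-2}$. The centering is handled by Lemma~\ref{meanvar}.

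Next make the $\xi_k$ independent, by the coupling of \cite[Chapter~5]{Rio}. Proceed in increasing order of $k$. Let $\mathcal A$ be generated by the earlier $\xi$'s and the auxiliary uniform variables used so far. The conditional quantile transform, with a new independent uniform variable, gives a copy $\xi_k^*$ of $\xi_k$ which is independent of $\mathcal A$ and satisfies
\[
\E|\xi_k-\xi_k^*|=\int_\R\E\big|\mu(\xi_k\le x\mid\mathcal A)-\mu(\xi_k\le x)\big|\,dx\lesssim\sqrt{n_j}\,\alpha(q_{j-1}).
\]
The $\xi_k^*$ are independent. By \eqref{summable}, the series $\sum_jn_j^{-1/2}\sum_{k\in\mathcal G_j}|\xi_k-\xi_k^*|$ converges a.s.

Finally we use Sakhanenko's theorem \cite{Sak}. It couples independent centered variables $\zeta_i\in\mathbb L^p$, $p>2$, with independent centered normal variables $N_i$ of the same variances so that
\[
\E\max_k\Big|\sum_{i\le k}(\zeta_i-N_i)\Big|^p\le C_p\sum_i\E|\zeta_i|^p .
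\]
Apply it to $(\xi^*_k)_{k\in\mathcal G_j}$, independently for each $j$. The right side is $O(n_j^{p/2}\Lambda_j)$, so by \eqref{Lambda} the maximal error is a.s.\ $o(\sqrt{n_j})$. The normal variables can be realized as the increments $B(t_{k+2^j})-B(t_k)$ of a Brownian motion.
\end{proof}

\subsection{Construction of $g$}

By \eqref{Lambda} we can choose $0<x_j\le\sqrt{n_j}$ with
\[
x_j=o(\sqrt{n_j}),\qquad x_j2^{-j/2}\to\infty,\qquad\sum_j(\sqrt{n_j}/x_j)^p\Lambda_j<\infty .
\]
Then $\pi_j:=\mu\{|U_j|>x_j\}+j^{-\gamma}$ satisfies $\sum_jK_j\pi_j<\infty$. Let $g_j$ be the median of $(Z^j_k)_{0\le k<2^j}$.

\begin{lem}\label{osc}
Outside an event $E_j$ with $\mu(E_j)\lesssim\pi_j$, we have $|S_k+g_j\circ T^k-Z_0^j|\le9x_j$ for all $0\le k\le2^j$.
\end{lem}

\begin{proof}
For $0\le k\le2^j-4q_j$, write
\[
U_j=(Z^j_k-Z^j_0)+(Z^j_{k+2q_j}-Z^j_k)+(Z^j_{2^j-2q_j}-Z^j_{k+2q_j}).
\]
The second term is a gap term. The first and the third are separated by a gap of length $q_j$. By \eqref{Ztight}, the third has modulus at most $x_j$ with probability at least $1/2$. Therefore
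\[
\tfrac12\mu\{|Z_k^j-Z_0^j|>3x_j\}\le\mu\{|U_j|>x_j\}+O(j^{-\gamma}).
\]
Every $k<2^{j+1}$ is a sum of three integers from $[0,2^j-4q_j]$. By stationarity, $\mu\{|Z_k^j-Z_0^j|>9x_j\}\lesssim\pi_j$ for all $k<2^{j+1}$.

Let $E_j$ be the event that $|Z^j_k-Z^j_0|>9x_j$ for at least $2^{j-1}$ of these $k$. Markov's inequality gives $\mu(E_j)\lesssim\pi_j$. The lemma follows, since $S_k+g_j\circ T^k$ is the median of $(Z^j_i)_{k\le i<k+2^j}$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{Ap}]
Let $E'_j:=E_j\cup E_{j+1}\cup\{|Z_0^{j+1}-Z_0^j|>x_j\}$ and $y_j:=10x_j+9x_{j+1}$. Outside $E'_j$,
\[
|g_{j+1}-g_j|\circ T^k\le y_j\qquad\text{for all }0\le k\le2^j .
\]
We have $\sum_jK_j\mu(E_j')<\infty$. So for almost every $\omega$ there is $j_2(\omega)$ such that $T^k\omega\notin E'_j$ whenever $j\ge j_2(\omega)$ and $k$ is a multiple of $2^j$ in $[0,n_{j+1})$. In particular,
\[
J:=\min\{j\ge j_1:\ |g_{i+1}-g_i|\le y_i\text{ for all }i\ge j\}
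\]
is a.s.\ finite. We define $g:=g_J$ and $\tilde f:=f-g+g\circ T$.

Let $j\ge j_2(\omega)$ and $n_j\le n<n_{j+1}$. Then $|g_{i+1}-g_i|(T^n\omega)\le y_i$ for all $i\ge j$, so $J(T^n\omega)\le j$. By the definition of $J$, it follows that $|g-g_j|(T^n\omega)\le\sum_{i<j}y_i$. Let $k$ be the last point of $\mathcal G_j$ with $k\le n$. Lemma~\ref{osc}, applied at $T^k\omega$, gives
\[
|S_n+g\circ T^n-Z^j_k|\le9x_j+\sum_{i<j}y_i=o(\sqrt{n_j}).
\]
The probability that $B$ oscillates by more than $\eps\sqrt{n_j}$ on one of the intervals $[t_k,t_{k+2^j}]$, $k\in\mathcal G_j$, is $O(K_je^{-c\eps^2K_j})$, which is summable. With Proposition~\ref{grid} we obtain
\[
S_n(\tilde f)=S_n+g\circ T^n-g=B(t_n)+o(\sqrt n)\quad\text{a.s.}
\]

This is the form of approximation found by Major \cite{Major} in the i.i.d.\ case. Since $t_n/n\to\sigma^2$, we have $\max_{k\le n}|B(t_k)-B(\sigma^2k)|/\sqrt n\to0$ in probability and $B(t_n)-B(\sigma^2n)=o(\sqrt{n\log\log n})$ a.s. The remaining assertions follow.
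\end{proof}

\subsection{Proof of Theorem~\ref{A}}

The three cases are clearly incompatible. Consider $f^s(\omega,\omega'):=f(\omega)-f(\omega')$ on the product system; it also satisfies \eqref{rate}. In this subsection $S_n$, $\varphi_n$, $\tau$, $Z^j_k$, $U_j$ and the related objects refer to $f^s$. Thus $\varphi_n(t)=|\E e^{\ii tS_n(f)}|^2\in[0,1]$.

\begin{lem}\label{center}
Let $e\in\{0,1/2\}$. If $(S_n/n^e)$ is tight, then so is $((S_n(f)-na)/n^e)$ for some $a\in\R$.
\end{lem}

\begin{proof}
Let $b_n$ be a median of the law of $S_n(f)$. By the symmetrization inequality, $((S_n(f)-b_n)/n^e)$ is tight. Hence $|b_{k+l}-b_k-b_l|\lesssim(k+l)^e$. It follows that $b'_n:=\lim_i2^{-i}b_{2^in}$ exists, is additive in $n$, and satisfies $|b_n'-b_n|\lesssim n^e$. Take $a=b_1'$.
\end{proof}

By \eqref{kappa},
\begin{equation}\label{submult}
\varphi_n(t)\le\varphi_k(t)^R+R\kappa(t)\qquad\text{if }n\ge Rk .
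\end{equation}
Since $(1-2\delta/R)^R\le e^{-2\delta}<1-\delta$, for each integer $R\ge1$ there is $\theta_R>0$ such that
\begin{equation}\label{root}
1-\varphi_k(t)\le2\delta/R\qquad\text{whenever }|t|\le\min(\theta_R,\tau(Rk)).
\end{equation}

Suppose first that $\inf_n\tau(n)>0$. Then \eqref{root} shows that the $\varphi_k$ are equicontinuous at $0$, so $(S_n)$ is tight. By Lemma~\ref{center}, $(S_n(f-a))$ is tight for some $a$. Schmidt's theorem \cite{Schmidt} states that a real function with tight partial sums is a coboundary. So \ref{cob} holds.

From now on $\tau(n)\to0$. For large $j$ put $\lambda_j:=1/(2^{j/2}\tau(2^j))$.

\begin{lem}\label{scale}
For large $j$, the pair $(j,\lambda)$ is admissible for every $\lambda\ge\lambda_j$, and $|\chi_j(\tau(2^j))|\le1-\delta/2$. Moreover,
\begin{equation}\label{power2}
\sup\big\{|\varphi_{r2^j}(t)-\chi_j(t)^r|:\ r\le K_j,\ |t|\le\tau(2^j)\big\}\to0 .
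\end{equation}
\end{lem}

\begin{proof}
Combine \eqref{root} for $R=8$ with the inequality $1-\varphi_k(2t)\le4(1-\varphi_k(t))$. This gives $\tau(n)\ge2\tau(8n)$ for large $n$. As $\ell_j^7\le2^{j/2}$, we get $\tau(\ell_j^7)\ge2^{\lfloor j/6\rfloor}\tau(2^j)$, which proves admissibility.

Since $q_j/2^j\to0$, \eqref{root} and \eqref{trunc} give $\max_{k<q_j}\E\min(\tau(2^j)^2S_k^2,1)\to0$. By \eqref{medtail}, $\tau(2^j)Z_0^j\to0$ in probability. Now \eqref{power2} follows from \eqref{power} with $\lambda=\lambda_j$.

Let $t=\tau(2^j)$. By maximality of $t$, we have $\varphi_k(t)=1-\delta$ for some $k\le2^j$. So $\varphi_{2^j}(t)\le1-\delta+\kappa(t)$ by \eqref{submult}. Apply \eqref{power2} with $r=1$.
\end{proof}

\begin{propo}\label{dicho}
Either $\tau(n)\asymp n^{-1/2}$ for large $n$, or $\sqrt n\,\tau(n)\to0$.
\end{propo}

\begin{proof}
For $t=\tau(2^j)$ we have $V_j(\lambda_j)\ge\E F(t\tilde U_j)\gtrsim1-|\chi_j(t)|^2$. By Lemma~\ref{scale}, there are $c_1>0$ and $j_3$ such that $V_j(\lambda_j)\ge c_1$ for $j\ge j_3$. Increase $j_3$ so that admissibility holds from $j_3$ on and $\sum_{j\ge j_3}e_j\le c_1/2$.

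Let $\lambda_j^*:=\max_{j_3\le i\le j}\lambda_i$. Apply Proposition~\ref{mono} with $\lambda=\lambda_j^*$, from the index where this maximum is attained up to $j$. We obtain
\begin{equation}\label{Vlower}
V_j(\lambda_j^*)\ge c_1/2,\qquad j\ge j_3 .
\end{equation}

Put $t_j^*:=1/(\lambda_j^*\sqrt{n_j})\le\tau(2^j)$ and fix $R$. Suppose that $j$ is large, depending on $R$, and that $\tau(Rn_j)\ge t_j^*$. By \eqref{root} and \eqref{power2}, we then have $|\chi_j(t)|^{K_j}\ge1-3\delta/R$ for $|t|\le t_j^*$. So $V_j(\lambda_j^*)\lesssim1/R$ by \eqref{Vupper}. If $R$ was chosen large enough, this contradicts \eqref{Vlower}.

For that $R$, we conclude that $\sqrt{n_j}\,\tau(Rn_j)\le1/\lambda_j^*$ for all large $j$. As $\tau$ is monotone and $n_{j+1}/n_j\to2$,
\[
\limsup_n\sqrt n\,\tau(n)\le\frac{\sqrt{2R}}{\sup_{j\ge j_3}\lambda_j}<\infty .
\]
If $(\lambda_j)$ is unbounded, the right side is $0$. If it is bounded, then also $\tau(n)\gtrsim n^{-1/2}$.
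\end{proof}

\emph{The case $\tau(n)\asymp n^{-1/2}$.} By \eqref{root}, the functions $u\mapsto\varphi_k(u/\sqrt k)$ are equicontinuous at $0$, so $(S_n/\sqrt n)$ is tight. Lemma~\ref{center} and Theorem~\ref{Ap} show that $(S_n(f)-na)/\sqrt n$ converges to some $N(0,\sigma^2)$. If $\sigma=0$, then $\max_{k\le n}\mu\{|S_k|>\eps\sqrt n\}\to0$ for every $\eps>0$, which would give $\sqrt n\,\tau(n)\to\infty$. So $\sigma>0$ and \ref{clt} holds.

\smallskip
\emph{The case $\sqrt n\,\tau(n)\to0$.} By Esseen's concentration inequality, the supremum in \ref{diss} is at most a constant times $\int_{-1}^1\varphi_n(u/\sqrt n)^{1/2}du$. Suppose that \ref{diss} fails. Then there is $c\in(0,1)$ such that, for infinitely many $n$, the set
\[
H_n:=\{u\in[-1,1]:\ \varphi_n(u/\sqrt n)\ge c\}
\]
has Lebesgue measure at least $c$. Fix $R$ and take such an $n$ large. By \eqref{submult}, $\varphi_k(u/\sqrt n)\ge(c/2)^{1/R}$ for $u\in H_n$ and $k\le n/R$.

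The set of $u\in[-1,1]$ with $1-\cos ux\le\eps\min(x^2,1)$ has measure $O(\sqrt\eps)$, uniformly in $x\ne0$. So $\int_{H_n}(1-\cos ux)\,du\ge c'\min(x^2,1)$, where $c'>0$ depends only on $c$. Hence
\[
\E\min(S_k^2/n,1)\le2\big(1-(c/2)^{1/R}\big)/c',\qquad k\le n/R .
\]
For large $R$ this is at most $\delta/2$. Then $\tau(\lfloor n/R\rfloor)\ge n^{-1/2}$ for infinitely many $n$, a contradiction. So \ref{diss} holds.

It remains to prove the last assertion of the theorem. Here $\lambda_j\to\infty$. By Lemma~\ref{scale}, $\mu\{\tau(2^j)|U_j|>\delta/4\}\ge\delta/8$. So for a suitable sign $s_j$, the event $A_j:=\{s_jU_j>\delta\lambda_j2^{j/2}/4\}$ has probability at least $\delta/16$. Take $r_j:=\lfloor\eps\log j\rfloor$, with $\eps>0$ so small that $(\delta/16)^{r_j}\ge j^{-1/2}$, and let
\[
D_j:=\bigcap_{r_j\le i<2r_j}T^{-i2^j}A_j .
\]
Then $\mu(D_j)\ge j^{-1/2}-r_j\alpha(q_j)$, so $\sum_j\mu(D_j)=\infty$. The events $D_j$ and $D_{j+1}$ are separated by a gap of length $q_j$. Hence $\mu(\bigcap_{j\ge i}D_j^c)\le\sum_{j\ge i}\alpha(q_j)\to0$, and a.s.\ infinitely many $D_j$ occur.

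By \eqref{gap} and the Borel--Cantelli lemma, the gap terms between the blocks of $D_j$ are eventually at most $2\lambda_j2^{j/2}j^{-2}$. With $N:=r_j2^j$, we get a.s.\ for infinitely many $j$
\[
2\max_{k\le3N}|S_k|\ge|Z^j_{2N}-Z^j_N|\gtrsim\lambda_jr_j2^{j/2}\asymp\lambda_j\sqrt{N\log\log N}.
\]
So $\limsup_n|S_n(f^s)|/\sqrt{n\log\log n}=\infty$ a.s. If the upper limit for $S_n(f)-b_n$ were finite on a set $E$ of positive measure, the one for $f^s$ would be finite on $E\times E$. This completes the proof. \qed

\subsection{Proof of Theorem~\ref{B}}

We add independent Gaussian sequences which are spread out over sparse random times. This idea comes from Bradley's $\rho$-mixing counterexamples \cite{Bradley80,Bradley87}. The correlation bound in the next lemma follows the method of Helson and Sarason \cite{HS}.

For $r\ge2$ let
\[
D_i(z):=2^{-i}\sum_{0\le k<2^i}z^k,\qquad h_r(z):=\prod_{i=1}^{r^2-r}\Big(1-\frac{D_i(z)}{r+i}\Big).
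\]
Let $\zeta=\zeta^{(r)}$ be a centered stationary Gaussian sequence with spectral measure $|h_r(e^{\ii\theta})|^2d\theta/2\pi$.

\begin{lem}\label{gauss}
We have $h_r(1)=1/r$. On the unit circle $|h_r|\lesssim1$, and $h_r(z)\to1$ as $r\to\infty$ if $z\ne1$. Moreover $\rho_\zeta(k)\lesssim1/(r+\log k)$ for $k\ge1$. The constants are absolute.
\end{lem}

\begin{proof}
The product at $z=1$ telescopes. For $z=e^{\ii\theta}$ with $0<|\theta|\le\pi$, we have $|D_i-1|\le2^i|\theta|$ and $|D_i|\le\pi/(2^i|\theta|)$. The factors with $2^i|\theta|\le1$ therefore have modulus at most $1$, and $\sum|D_i|\le2\pi$ over the other factors. This gives the bound on $h_r$. Its limit follows from $\sum_i|D_i(z)|<\infty$. The same two estimates give $\sum_i|\operatorname{Im}D_i|\lesssim1$.

Write $h_r=h'h''$, where $h'$ collects the factors with $2^{i+1}\le k$. Then $\deg h'<k$ and $|\arg h''|\lesssim1/(r+\log k)$. For Gaussian sequences, $\rho$ can be computed on linear combinations \cite{KR}. So we must bound $\int z^kPQ|h_r|^2\,d\theta/2\pi$ for polynomials $P,Q$ of norm one in $\mathbb L^2(|h_r|^2d\theta/2\pi)$. On the circle,
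\[
z^kPQ|h_r|^2\,h''/\overline{h''}=z^k\overline{h'}\,PQh'(h'')^2
\]
is a polynomial without constant term, so its integral vanishes. Hence $\rho_\zeta(k)\le\sup|1-h''/\overline{h''}|\le2\sup|\arg h''|$.
\end{proof}

\emph{The components.} Let $r$ be a multiple of $4$. Let $(\eps_k)$ be i.i.d.\ Bernoulli variables of mean $2^{-r}$, independent of $\zeta$. Define $N_k$, $k\in\mathbb Z$, by $N_0=0$ and $N_k-N_{k-1}=\eps_k$. Put $M_r:=2^{3r/4}$ and
\[
Y_k^{(r)}:=\eps_k\zeta_{N_k},\qquad X_k^{(r)}:=\frac{2^{r/2}}{M_r}\sum_{0\le i<M_r}Y^{(r)}_{k-i}.
\]
These sequences are strictly stationary, and $Y^{(r)}_1+\dots+Y^{(r)}_n=\zeta_1+\dots+\zeta_{N_n}$. Given $N_n$, this sum is centered normal with variance $O(N_n)$. Since $N_{M_r}$ is binomial with mean at most $1$, we get $\|X_0^{(r)}\|_s\le C_s2^{-r/4}$ for every $s<\infty$.

Let $w_r(n):=n^{-1}\Var\sum_{0\le k<n}X_k^{(r)}$. By Minkowski's inequality and Lemma~\ref{gauss},
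\[
w_r(n)\lesssim\min(1,n2^{-r/2}),\qquad\limsup_nw_r(n)\le h_r(1)^2=r^{-2}.
\]
We can therefore choose inductively $r_1<r_2<\cdots$ and $0=m_0<m_1<\cdots$ such that $w_{r_i}(n)\le2r_i^{-2}$ unless $m_{i-1}<n<m_i$. Take the components independent, add an independent i.i.d.\ standard normal sequence $(W_k)$, and set
\[
X_k:=W_k+\sum_iX_k^{(r_i)}.
\]
This sequence is centered and has moments of all orders, and $\Var S_n\asymp n$.

\smallskip
\emph{The mixing rate.} Conditioning on $N_n=l$ changes neither the law of $(Y^{(r)}_k)_{k\le0}$ nor that of $(Y^{(r)}_k)_{k>n}$. Under this conditioning, the first is a function of $(\eps_k,\zeta_k)_{k\le0}$, and the second is a function of $(\eps_k)_{k>n}$ and $(\zeta_k)_{k>l}$. Hence, uniformly in $r$,
\[
\rho_{Y^{(r)}}(n+1)\le\E\rho_\zeta(N_n+1)\lesssim1/\log n .
\]
For $n\le4^r$, the last bound follows from $\rho_\zeta\lesssim1/r$. For $n>4^r$, we have $\E N_n\ge\sqrt n$, so $\mu\{N_n<\sqrt n/2\}\le4/\sqrt n$, and the bound follows again from Lemma~\ref{gauss}.

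Consider the event that $Y^{(r_i)}_k=0$ for all $i$ and all $k$ with $2n-M_{r_i}<k\le n$. On it, $(X_k)_{k\ge2n}$ agrees with a function of the $W_k$ and $Y_k^{(r_i)}$ with $k>n$. Its complement has probability at most $\sum_{r:\,M_r>n}M_r2^{-r}\lesssim n^{-1/3}$. So $\alpha(2n)\lesssim1/\log n$.

\smallskip
\emph{The limit.} Let $r=r_i$ and $n=2^r$. Outside an event of probability at most $2M_r2^{-r}$, we have $n^{-1/2}\sum_{0\le k<n}X_k^{(r)}=\sum_{0\le k<n}Y_k^{(r)}$. As $i\to\infty$, $N_n$ converges in law to a Poisson variable of mean $1$. By Lemma~\ref{gauss}, $\zeta^{(r)}$ converges in finite dimensional distributions to an i.i.d.\ standard normal sequence. So this part of $S_n/\sqrt n$ has a nondegenerate compound Poisson limit. The rest is independent of it and has bounded variance, hence converges along a subsequence. By Cram\'er's decomposition theorem, the resulting limit of $S_n/\sqrt n$ is neither normal nor degenerate. \qed

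\subsection{Proof of Theorem~\ref{C}}

We first recall the classical consequences of strong mixing (compare \cite[Chapter~18]{IL}). By \eqref{kappa} and convergence of types, $\nu$ is strictly stable of some index $s\in(0,2]$, and $a_{k+l}^s\sim a_k^s+a_l^s$ as $k+l\to\infty$. Hence $\max_{k\le n}a_k\sim a_n$ and $a_{\lfloor nt\rfloor}/a_n\to t^{1/s}$. Inserting slowly growing gaps, we get convergence of the finite dimensional distributions of $S_{\lfloor nt\rfloor}/a_n$ to those of the L\'evy process. We also get, for each $\eps>0$,
\begin{equation}\label{negl}
\lim_{\theta\to0}\limsup_n\max_{k\le\theta n}\mu\{|S_k|>\eps a_n\}=0 .
\end{equation}
A coboundary does not change the finite dimensional limits, so we only need one which gives tightness.

Let $\mathcal P_k:=\F_{-\infty}^{k-1}$. Let $\Delta_m$ be the total variation distance between the conditional law of $(X_k)_{k\ge m}$ given $\mathcal P_0$ and its unconditional law. The sequence $\Delta_m$ is nonincreasing and has mean $\beta(m+1)$, so it tends to $0$ a.s. By Egorov's theorem there is $A\in\mathcal P_0$ of positive measure on which each of the following convergences is uniform:
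\[
\Delta_m\to0\ \ (m\to\infty),\qquad\mu\Big(\sum_{0\le k<m}|X_k|>x\Bigm|\mathcal P_0\Big)\to0\ \ (x\to\infty,\ m\text{ fixed}).
\]
For all $k$, $m$ and $x$,
\[
\mu(|S_k|>2x\mid\mathcal P_0)\le\mu\Big(\sum_{0\le i<m}|X_i|>x\Bigm|\mathcal P_0\Big)+\Delta_m+\max_{l\le k}\mu\{|S_l|>x\}.
\]
Fix $\eps>0$ and put
\[
u_n(\theta):=\max_{k\le\theta n}\operatorname*{ess\,sup}_A\mu(|S_k|>\eps a_n\mid\mathcal P_0).
\]
By the last inequality and \eqref{negl}, $\lim_{\theta\to0}\limsup_nu_n(\theta)=0$.

Call $k$ a \emph{visit} if $T^k\omega\in A$. By ergodicity of the process, the visits are a.s.\ unbounded in both directions. Let $v(k)$ be the last visit not exceeding $k$. With the convention $S_{-l}:=-(X_{-l}+\dots+X_{-1})$, put $g:=S_{v(0)}$ and $\tilde f:=f-g+g\circ T$. Then
\[
S_k(\tilde f)=S_{v(k)}-S_{v(0)}.
\]

Let $v_0$ be the first nonnegative visit. Let $v_{i+1}$ be the first visit $k>v_i$ with $|S_k-S_{v_i}|>2\eps a_n$, or $\infty$ if there is none. These are stopping times for $(\mathcal P_k)$. We apply Ottaviani's argument, as one does for $\phi$-mixing sequences. On $\{v_i<\infty\}$ put $N:=v_i+\lfloor\theta n\rfloor$. If $v_{i+1}\le N$ and $|S_N-S_{v_{i+1}}|\le\eps a_n$, then $|S_N-S_{v_i}|>\eps a_n$. Both $v_i$ and $v_{i+1}$ are visits, so
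\[
(1-u_n(\theta))\,\mu(v_{i+1}-v_i\le\theta n\mid\mathcal P_{v_i})\le u_n(\theta).
\]

Choose first $\theta_0$ with $\limsup_nu_n(\theta_0)<1/3$. For large $n$, each difference $v_{i+1}-v_i$ then exceeds $\theta_0n$ with conditional probability at least $1/2$. So for each $M$, the number of $v_i\le Mn$ is bounded in probability. Next take $\theta$ small. With probability as close to $1$ as we wish, for large $n$, all these $v_i$ satisfy $v_{i+1}-v_i>\theta n$.

On each of the intervals $[0,v_1),[v_1,v_2),\dots$, the oscillation of $S_k(\tilde f)/a_n$ is at most $4\eps+|S_{v_0}-S_{v(0)}|/a_n$. This verifies the tightness criterion for the $J_1$ topology of $D[0,\infty)$ \cite[Corollary~3.7.4]{EK}. The limit process is a.s.\ continuous at time $1$, so the convergence also holds in $D[0,1]$. \qed

\end{document}
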